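# A hyperbolic group of infinite Krull dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a torsion-free hyperbolic group Γ, linear over ℤ, that contains arbitrarily long chains of proper epimorphisms between three-generator subgroups, and for which Γ² has infinite Zariski dimension. So Louder's theorem that limit groups have finite Krull dimension does not extend from free groups to hyperbolic groups. We also show that the dimension of Gⁿ is at least 2ⁿ⁺¹ − 2 for every non-elementary torsion-free hyperbolic group G, including free groups.

## 1. Introduction

Let G be an equationally Noetherian group. The *Zariski dimension* dim Gⁿ is the supremum of the lengths of chains of non-empty irreducible algebraic subsets of Gⁿ.

A *G-limit group* is a finitely generated fully residually G group. In particular, every finitely generated subgroup of G is one. Limit groups over G *have finite Krull dimension* if, for each n, chains of proper (non-injective) epimorphisms between n-generator G-limit groups have bounded length.

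### Known results

Myasnikov and Romanovskiy [MR] developed this dimension theory and proved finiteness for finitely generated rigid solvable groups. They noted that much less was known for free and hyperbolic groups.

For a non-abelian free group F one has dim F¹ = 2 (see [CR]). Louder [L], answering a question of Sela, proved that limit groups over F have finite Krull dimension. He also proved the linear bound 3n for *strict* resolutions. Ould Houcine [OH1] proved that a smaller invariant, the Cantor–Bendixson rank, is finite over every linear group.

Torsion-free hyperbolic groups are equationally Noetherian [S], so every individual chain of proper epimorphisms of limit groups terminates. Fujiwara and Sela [FS, §1] record the existence of a uniform bound as an open problem. They show in [FS, §4] that a positive answer would imply their conjecture that the growth rates of every non-elementary hyperbolic group have order type ω^ω.

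### New results

The answer to this problem is negative, even for linear hyperbolic groups.

**Theorem A.** *There is a torsion-free hyperbolic group Γ, linear over ℤ and given by an explicit C′(1/20) presentation with 13 generators and 47 relators, with elements a, b such that the following hold.*

1. *For every k there are $h_0,\dots,h_k\in\Gamma$ such that the assignments $a\mapsto a$, $b\mapsto b$, $h_j\mapsto h_{j-1}$ define proper epimorphisms*
$$F_3\cong\langle a,b,h_k\rangle\to\langle a,b,h_{k-1}\rangle\to\cdots\to\langle a,b,h_0\rangle$$
*of finitely presented groups. In particular, limit groups over Γ do not have finite Krull dimension.*
2. *dim Γ² = ∞.*

Three is the least possible rank for such chains of subgroups (Remark 6.2).

The main step is a universality property of Γ. Call a subgroup of a finitely generated free group *closed* if it is finitely generated and closed in the pro-2 topology.

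**Theorem B.** *The subgroup A = ⟨a,b⟩ of Γ is free of rank two. For every closed subgroup S of A there is a conjugate K of A in Γ such that S ≤ K and the natural map $A*_SK\to\Gamma$ is injective.*

Even when the dimension is finite, it is far from linear in the number of variables.

**Theorem C.** *If G is a non-elementary torsion-free hyperbolic group, for instance a non-abelian free group, then $\dim G^n\ge 2^{n+1}-2$.*

Theorem A does not refute the growth conjecture. In §8 we observe that this conjecture holds for all linear torsion-free hyperbolic groups, Γ included. We do not settle it for non-linear ones.

### Method

In §3 we build long chains inside a free group, using one variable and a large closed subgroup S of constants. Theorem B then replaces all these constants by the two generators of K.

The group Γ is a multiple HNN extension of a free group. Its six stable letters act as the instructions of a stack machine, which can test membership in any closed subgroup of A.

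Padding relations with small cancellation words is Rips's idea [R]. Section 3 iterates the fact that $XcX^{-1}$ takes equal values at $x$ and $x'$ when $c=(x^{-1}x')^2$. A device of this kind appears in work on equalizers [E]. The passage to two variables uses subgroups of centralizer extensions, as in [OH2].

## 2. Preliminaries

We write $x^y=y^{-1}xy$.

### Limit groups

Let G be a non-elementary torsion-free hyperbolic group. A *restricted G-limit group* is a finitely generated group L ≥ G such that every finite subset of L is mapped injectively by some retraction L → G. We use two standard facts.

**(F1)** [BMR1; MR, §§2–3] The restricted G-limit groups are the coordinate groups of the irreducible algebraic sets. Suppose there is a chain of m proper epimorphisms between such groups, all fixing G pointwise, whose first term is generated by G and n further elements. Then dim Gⁿ ≥ m.

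**(F2)** [BMR2] A restricted G-limit group L is torsion-free, and the centralizers of its non-trivial elements are abelian and malnormal. The group L ∗ ℤ is a restricted G-limit group. So is ⟨L, t | [t,z] = 1⟩ whenever $C_L(z)=\langle z\rangle$.

### Closed subgroups

A subgroup of a finitely generated free group F is *open* if it contains a normal subgroup of 2-power index. The open subgroups define the pro-2 topology. This topology is Hausdorff, homomorphisms are continuous, and the topology induced on an open subgroup is its own pro-2 topology. The next lemma is well known [RZ].

**Lemma 2.1.**

(a) *Let S ≤ F be closed and let $y_1,\dots,y_m\notin S$. There is an open subgroup U ≥ S containing no $y_i$ such that S is the fundamental group of a connected based subgraph of the covering graph of U. In particular, S is a free factor of U.*

(b) *Free factors of open subgroups are closed.*

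(c) *Let S ≤ T ≤ F be finitely generated. If S is closed in F, it is closed in T. If S is closed in T and T is closed in F, then S is closed in F.*

*Proof.* (a) The based core graph of S has finitely many vertices $Sg_i$. Choose an open U ≥ S that avoids the elements $y_i$ and the elements $g_ig_j^{-1}$ with $i\neq j$. Then the core graph embeds in the covering graph of U.

(b), (c) A free factor T of an open subgroup U is the fixed set of a continuous retraction U → T. Hence T is closed, and its induced topology is its own pro-2 topology. By (a), this applies to every closed T. The first assertion of (c) follows from continuity of the inclusion T → F. ∎

## 3. Long chains with many constants

**Proposition 3.1.** *For every k ≥ 1 there are a closed subgroup S of the free group A = F(a,b) and elements $x_0,\dots,x_k\in A$ with the following properties. Put $P_j=\langle S,x_j\rangle$. Then $P_k=S*\langle x_k\rangle$ with $x_k\ne1$, and for 1 ≤ j ≤ k there is a proper epimorphism $P_j\to P_{j-1}$ that fixes S pointwise and sends $x_j$ to $x_{j-1}$.*

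*Proof.* The group A has closed subgroups of every finite rank. By Lemma 2.1(c) we may therefore work in
$$F=F'*F(e_0,\dots,e_{k-1}),\qquad F'=F(x_0,\dots,x_k).$$

Put $w_0(X)=X$. For 1 ≤ i ≤ k define
$$r_i=w_{i-1}(x_0)^{-1}w_{i-1}(x_i),\qquad c_i=r_i^2,\qquad w_i(X)=w_{i-1}(X)\,c_i\,w_{i-1}(X)^{-1}.$$
Thus $w_i(X)$ is a word in $X,c_1,\dots,c_i$. Put $y_i=w_i(x_0)$. Then
$$w_i(x_j)=y_i\qquad(0\le j\le i).\tag{1}$$
For j < i this follows by induction on i. For j = i it holds because $w_{i-1}(x_i)=y_{i-1}r_i$ and $r_i$ commutes with $c_i$.

Call a tuple *good* if it is a free basis of a closed subgroup. Goodness is preserved by Nielsen transformations and by two further moves:

- replacing an entry p by $p^2$;
- replacing an entry p by $pcp^{-1}$, where c is another entry.

Indeed, the words of even exponent sum in p form a subgroup of index two. It has a basis consisting of $p^2$ and the elements $c$, $pcp^{-1}$ for all other entries c. So Lemma 2.1(b),(c) applies.

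*Step 1. For 0 ≤ j ≤ i ≤ k, the tuple $(c_1,\dots,c_i,x_j,x_{i+1},\dots,x_k)$ is good in F′.*

This is clear for i = 0. Let i ≥ 1 and j < i, and start from the good tuple $(c_1,\dots,c_{i-1},x_j,x_i,\dots,x_k)$. Applying the second move i − 1 times replaces $x_i$ by $w_{i-1}(x_i)$. By (1), $y_{i-1}=w_{i-1}(x_j)$ is a word in the other entries. So Nielsen transformations replace $w_{i-1}(x_i)$ by $r_i$, and squaring gives $c_i$.

For j = i, start from $(c_1,\dots,c_{i-1},x_0,x_i,\dots,x_k)$. In the same way, replace $x_0$ successively by $w_{i-1}(x_0)$, by $r_i$ and by $c_i$.

In particular, $Q_j=\langle c_1,\dots,c_k,x_j\rangle$ is closed in F′ and is free on these generators.

*Step 2. If i < j, then $y_i\notin Q_j$.*

Otherwise the recursion $y_l=y_{l-1}c_ly_{l-1}^{-1}$ gives $y_{j-1}\in Q_j$. Then $r_j=y_{j-1}^{-1}w_{j-1}(x_j)\in Q_j$. So the basis element $c_j$ is a square in $Q_j$, which is impossible.

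*Step 3.* Put $d_i=y_ie_iy_i^{-1}$ for 0 ≤ i < k, and let
$$S=\langle c_1,\dots,c_k,\ e_0,\dots,e_{k-1},\ d_0,\dots,d_{k-1}\rangle.$$
By (1),
$$d_i=w_i(x_j)\,e_i\,w_i(x_j)^{-1}\qquad(j\le i<k).\tag{2}$$
Hence $P_j$ is generated by the tuple
$$(c_1,\dots,c_k,\ x_j,\ e_0,\dots,e_{k-1},\ d_0,\dots,d_{j-1}).\tag{3}$$

We claim that (3) is good in F. By Lemma 2.1(a) and Step 2, $Q_j$ is a free factor of an open subgroup U ≤ F′ containing none of $y_0,\dots,y_{j-1}$. The preimage Û of U under the retraction F → F′ is open in F. Its covering graph is that of U, with an $e_i$-loop added at every vertex for every i.

So Û has a basis consisting of any basis of U together with the elements $ge_ig^{-1}$, $g\in T_i$. Here $T_i$ is any right transversal of U in F′, and it may depend on i. Choose $T_i$ to contain 1, and also $y_i$ when i < j. Then (3) is part of a basis of Û, which proves the claim.

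The case j = k shows that $P_k=S*\langle x_k\rangle$ and that S is closed.

Define $P_j\to P_{j-1}$ on the basis (3) by sending $x_j$ to $x_{j-1}$ and fixing the other entries. By (2), applied to j and to j − 1, this map also fixes $d_i$ for i ≥ j. So it fixes S and is onto. It is not injective, since rank $P_{j-1}$ = rank $P_j$ − 1. ∎

## 4. The group Γ

Let W be the free group on the seven letters $a,b,\tau,a_0,a_1,b_0,b_1$. The last four are the *data letters*. We write them as $\ell_\varepsilon$, with ℓ ∈ {a,b} and ε ∈ {0,1}. Put
$$A=\langle a,b\rangle,\qquad W_0=\langle a,b,\tau\rangle,\qquad B=\langle\tau,a_0,a_1,b_0,b_1\rangle.$$

There are six *instructions*. Each instruction t has a graph $C_t$, which is either a sub-rose of the rose of W, or a double cover of that rose with vertices 0 and 1. The base vertex is 0. Each edge of $C_t$ has an *output* in B, given in the table below. There, v ∈ {0,1} is the initial vertex of the edge, and unlisted outputs are trivial.

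| t | graph $C_t$ | outputs |
|---|---|---|
| LOAD | rose on $a,b$ | $a\mapsto a_0,\ \ b\mapsto b_0$ |
| NOT | whole rose | $\ell_\varepsilon\mapsto\ell_{1-\varepsilon},\ \ \tau\mapsto\tau$ |
| PUSH | whole rose | $\ell_\varepsilon\mapsto\tau^{\varepsilon}\ell_0\tau^{-\varepsilon},\ \ \tau\mapsto\tau^2$ |
| POP | double cover in which only τ swaps the vertices | $a_\varepsilon\mapsto a_v,\ \ b_\varepsilon\mapsto b_\varepsilon,\ \ \tau\mapsto\tau^v$ |
| SUM | double cover in which only $a_1,b_1$ swap the vertices | $\ell_\varepsilon\mapsto\ell_v,\ \ \tau\mapsto\tau$ |
| TEST | rose on $a,b,\tau,a_0,b_0$ | all trivial |

Let $D_t=\pi_1(C_t,0)\le W$, and choose a maximal tree in each $C_t$. In total, 2 + 7 + 7 + 13 + 13 + 5 = 47 edges lie outside these trees. Number them 1,…,47, and multiply the output of edge i on the right by
$$u_i=b\prod_{j=1000i+1}^{1000(i+1)}\bigl(a^jba^{-j}b\bigr)\in A.$$
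Reading these padded outputs along loops defines homomorphisms $\varphi_t:D_t\to W$.

If edge i belongs to $C_t$, it determines a basis element $g_i$ of $D_t$, and
$$\varphi_t(g_i)=\alpha_iu_i\beta_i\qquad\text{with }\alpha_i,\beta_i\in B.$$
Each of $g_i,\alpha_i,\beta_i$ has length at most 3.

**Lemma 4.1.** *Each $\varphi_t$ is injective. If $S\le D_t$ is closed in W, then so is $\varphi_t(S)$.*

*Proof.* Let N be the kernel of the map $W\to\mathbb Z/2^{16}$ that sends a to 1 and the other letters to 0. Its Schreier basis contains the generators of B and the elements $z_j=a^jba^{-j}$ for 0 ≤ j ≤ 48000.

We have $u_i=z_0\prod_j(z_jz_0)$. The basis element $z_{1000i+1}$ therefore occurs exactly once in $\alpha_iu_i\beta_i$ and in none of the other 46 such words. Hence these 47 words form part of a basis of N. So $\varphi_t$ is injective and its image is closed. The second assertion follows from Lemma 2.1(c). ∎

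Let Γ be the multiple HNN extension whose stable letters are the six instructions:
$$\Gamma=\bigl\langle\, W,\ \mathrm{LOAD},\dots,\mathrm{TEST}\ \bigm|\ t^{-1}wt=\varphi_t(w)\ \ (w\in D_t)\,\bigr\rangle .$$
It contains W. It has 13 generators and the 47 cyclically reduced relators $t^{-1}g_i^{-1}t\,\alpha_iu_i\beta_i$.

**Lemma 4.2.** *This presentation satisfies C′(1/20). The group Γ is torsion-free, hyperbolic and linear over ℤ.*

*Proof.* Every relator has length greater than $2\sum_{j=1001}^{2000}j>3\cdot10^6$.

A word $ba^jb$ with |j| > 1000 occurs at most once among all the cyclic relators and their inverses. So a piece contains no such word and no inverse of one. It therefore meets at most two of the long powers of a, and its length is at most $2\cdot48000+13<10^5$. This proves C′(1/20).

No relator is a proper power, so Γ is torsion-free and hyperbolic. It is cocompactly cubulated [W], hence virtually special [A], hence linear over ℤ [HW]. ∎

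## 5. Proof of Theorem B

A *program* is a positive word $\pi=t_1\cdots t_m$ in the instructions. It defines a partial map $\varphi_\pi=\varphi_{t_m}\circ\cdots\circ\varphi_{t_1}$ on W, whose domain we denote by $D_\pi$. By Britton's lemma,
$$D_\pi=W\cap\pi W\pi^{-1},\qquad\varphi_\pi(w)=\pi^{-1}w\pi.\tag{4}$$

**Proposition 5.1.** *For every closed S ≤ A there is a non-empty program π such that $D_\pi=S$ and $\varphi_\pi(S)$ is a closed subgroup of A.*

Fix S. By Lemma 2.1(a) there is an open subgroup U ≤ A, with covering graph (Y,o), and a connected subgraph $Y_0\ni o$ such that $\pi_1(Y_0,o)=S$. An edge e of Y has a label ℓ(e) ∈ {a,b}, an initial vertex $e^-$ and a terminal vertex $e^+$. The group A acts on the vertices of Y on the right through a finite 2-group.

For a function f from the vertices to ℤ/2, put $df(e)=f(e^+)-f(e^-)$. We identify ℤ/2 with {0,1} when an integer is needed. Let $\sigma:W_0\to\mathbb Z$ be the exponent sum of τ.

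**Definition.** Let r and s be functions on the edges of Y, with values in ℤ/2 and ℤ respectively. A program π *has state (r,s)* if $U\le D_\pi\le A$ and there are elements
$$\lambda(e)=p_e\,\ell(e)_{r(e)}\,q_e,\qquad p_e,q_e\in W_0,\quad\sigma(p_e)=s(e)=-\sigma(q_e),$$
with the following property. For every $w\in D_\pi$, the element $\varphi_\pi(w)$ is the product of the $\lambda(e)^{\pm1}$ along the path in Y that starts at o and spells w.

Informally, each edge carries a one-bit register r(e) and a stack of bits s(e).

**Lemma 5.2.** *LOAD has state (0,0). Suppose that π has state (r,s). Then:*

(a) *π·NOT has state (r + 1, s).*

(b) *π·PUSH has state (0, 2s + r).*

(c) *π·POP has state (r′, ⌊s/2⌋), where r′ = s mod 2 on a-edges and r′ = r on b-edges.*

(d) *If r = df, then π·SUM has state (r′, s), where $r'(e)=f(e^-)-f(o)$. Its domain is $\{w\in D_\pi: f(ow)=f(o)\}$.*

*Proof.* The padding words $u_i$ lie in $W_0$ and have σ = 0, so they can always be absorbed into $p_e$ and $q_e$. The statement about LOAD, and parts (a) and (b), can then be read from the table.

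(c) Let v ∈ {0,1} be the parity of s(e), and lift λ(e) to $C_{\rm POP}$ starting at 0. The factor $p_e$ lifts to a path from 0 to v, the data letter to a loop at v, and $q_e$ to a path from v to 0. So λ(e) lifts to a loop, and the domain does not shrink.

Suppose that a word $p\in W_0$ lifts to a path from $v_1$ to $v_2$. Its output lies in $W_0$ and has τ-exponent sum $(\sigma(p)+v_1-v_2)/2$, as one checks on single edges. The outputs of $p_e$ and $q_e$ therefore have exponent sums ⌊s(e)/2⌋ and −⌊s(e)/2⌋. The data letter becomes $a_v$ on an a-edge and is unchanged on a b-edge.

(d) Lift λ(e) to $C_{\rm SUM}$ starting at the vertex $f(e^-)-f(o)$. Since r = df, the lift ends at $f(e^+)-f(o)$. These lifts therefore concatenate along paths of Y. The lift of $\varphi_\pi(w)$ starting at 0 ends at f(ow) − f(o). This gives the stated domain, which contains U.

The words $p_e,q_e$ lift to loops, whose outputs lie in $W_0$ and have unchanged values of σ. The new subscript of the data letter is its initial vertex $f(e^-)-f(o)$. ∎

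**Lemma 5.3.** *For every ℤ/2-valued function f on the vertices of Y, and every ℤ/2-valued function r on its edges, there are programs 𝖵(f) and 𝖤(r) with the following property. If π has state (0,s), then π·𝖵(f) has state $(e\mapsto f(e^-),\,s)$ and π·𝖤(r) has state (r,s).*

*Proof.* Let $r_\ell(v)$ be the value of r on the ℓ-edge leaving v. Set 𝖵(0) equal to the empty program, and define
$$\mathsf E(r)=\mathsf V(r_a)\cdot\mathrm{PUSH}\cdot\mathsf V(r_b)\cdot\mathrm{POP},$$
$$\mathsf V(f)=\mathsf E(df)\cdot\mathrm{SUM}\cdot\mathrm{NOT}^{f(o)}\qquad(f\ne0).$$

This recursion terminates. We have $(df)_\ell=\partial_\ell f$, where $\partial_\ell f(v)=f(v\ell)-f(v)$. The operators $\partial_a,\partial_b$ come from the augmentation ideal of the group algebra of a finite 2-group over ℤ/2, and this ideal is nilpotent. So there is a least m = m(f) ≥ 0 such that every product of m of these operators kills f. If f ≠ 0, then $m(\partial_\ell f)<m(f)$.

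Correctness follows by induction along the same recursion. By Lemma 5.2(b),(c), the four parts of 𝖤(r) produce the successive states
$$(r_a(e^-),\,s),\qquad(0,\,2s+r_a(e^-)),\qquad(r_b(e^-),\,2s+r_a(e^-)),\qquad(r,\,s).$$
The claim for 𝖵(f) then follows from Lemma 5.2(d),(a). ∎

*Proof of Proposition 5.1.* Let δ be the indicator function of the vertex o. Let χ be the indicator function of the set of edges outside $Y_0$. Put
$$\pi'=\mathrm{LOAD}\cdot\mathsf E(d\delta)\cdot\mathrm{SUM}\cdot\mathrm{PUSH}\cdot\mathsf E(\chi),\qquad\pi=\pi'\cdot\mathrm{TEST}.$$
By Lemmas 5.2 and 5.3, π′ has state (χ,s) for some s. The displayed SUM forces ow = o for every w in the domain. Hence $D_{\pi'}=U$.

Let w ∈ U be a reduced word. Then $\varphi_{\pi'}(w)$ is a product of data letters and their inverses, one for each letter of w, separated by elements of $W_0$. Erasing the subscripts of these data letters gives back w. So no two consecutive ones are mutually inverse, and none cancels in $W=W_0*F(a_0,a_1,b_0,b_1)$.

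It follows that $\varphi_{\pi'}(w)$ lies in $D_{\rm TEST}=W_0*F(a_0,b_0)$ if and only if χ vanishes on every edge of the loop that spells w. This says exactly that w ∈ S. Hence $D_\pi=S$.

The subgroup S is closed in W, because A is a free factor of W. By Lemma 4.1, $\varphi_\pi(S)$ is closed in W. It lies in A, because all padded outputs of TEST lie in A. So it is closed in A. ∎

*Proof of Theorem B.* Apply Proposition 5.1 twice. Choose $\pi_1$ with domain S, and then $\pi_2$ with domain $S'=\varphi_{\pi_1}(S)$. Put $g=\pi_1\pi_2$ and $K=gAg^{-1}$. Since $g^{-1}Sg=\varphi_{\pi_2}(S')\le A$, we have S ≤ K.

In the Bass–Serre tree 𝒯 of Γ, consider the vertices $v_0=W$, $v_1=\pi_1W$ and $v_2=gW$. A positive word in the stable letters traces a path without backtracking, so $v_1$ is an interior point of $[v_0,v_2]$. The group A fixes $v_0$, and K fixes $v_2$. By (4),
$$\operatorname{Stab}[v_0,v_1]=S,\qquad\operatorname{Stab}[v_1,v_2]=\pi_1S'\pi_1^{-1}=S.$$
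So every element of A∖S or K∖S moves $v_1$.

Let $\mathcal T_A$ and $\mathcal T_K$ be the components of $\mathcal T\setminus\{v_1\}$ that contain $v_0$ and $v_2$ respectively. They are disjoint.

Take γ ∈ A∖S and $x\notin\mathcal T_A$. Then $v_1\in[v_0,x]$, so $\gamma v_1\in[v_0,\gamma x]$. The points $v_1$ and $\gamma v_1$ are distinct and equidistant from $v_0$. Hence $v_1\notin[v_0,\gamma x]$, that is, $\gamma x\in\mathcal T_A$. In the same way, K∖S maps the complement of $\mathcal T_K$ into $\mathcal T_K$.

A non-empty alternating product of elements of A∖S and K∖S therefore sends $v_1$ into $\mathcal T_A\cup\mathcal T_K$, and so is non-trivial. Thus $A*_SK\to\Gamma$ is injective. ∎

## 6. Proof of Theorem A

### Part 1

Take S, $x_j$ and $P_j$ from Proposition 3.1, and $K=gAg^{-1}$ from Theorem B. Since $S\le P_j\le A$, the normal form theorem for $K*_SA$ gives
$$\langle K,x_j\rangle=\langle K,P_j\rangle=K*_SP_j.$$
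This group is finitely presented. For j = k it is $K*\langle x_k\rangle\cong F_3$.

The epimorphism $P_j\to P_{j-1}$ fixes S, so it extends by the identity on K to an epimorphism $K*_SP_j\to K*_SP_{j-1}$. This extension is not injective, because its restriction to $P_j$ is not. Conjugating by g and setting $h_j=g^{-1}x_jg$ proves part 1. ∎

### Part 2

**Lemma 6.1.** *Let x, y ∈ {a,b}, γ ∈ Γ and m, n ≠ 0. If $\gamma^{-1}x^m\gamma=y^n$, then x = y and γ ∈ ⟨x⟩.*

*Proof.* We may replace γ by a shortest word representing an element of ⟨x⟩γ⟨y⟩. If this word is empty, then $x^m=y^n$ in W, and the conclusion follows.

Otherwise $\gamma^{-1}x^m\gamma y^{-n}$ is freely reduced and is trivial in Γ. By Greendlinger's lemma [LS, V.4.4], it has a subword v in common with a symmetrized relator R, with $|v|>\frac{17}{20}|R|$. Split v into its parts lying in $\gamma^{-1}$, $x^m$, $\gamma$ and $y^{-n}$.

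The parts in the two powers each have length at most 48000 < |R|/20. The other two parts each have length at most |R|/2, since γ is geodesic. If both are non-empty, they are a suffix of $\gamma^{-1}$ and a prefix of γ. The shorter one then occurs in both R and $R^{-1}$, so it is a piece. In all cases $|v|<(\frac12+\frac3{20})|R|$, a contradiction. ∎

Consider the groups
$$\Gamma_1=\langle\Gamma,p\mid[p,a]=1\rangle,\qquad\Gamma_2=\langle\Gamma_1,q\mid[q,b]=1\rangle.$$
By Lemma 6.1, $C_\Gamma(a)=\langle a\rangle$, $C_\Gamma(b)=\langle b\rangle$, and b is not conjugate into ⟨a⟩. So b fixes exactly one vertex of the Bass–Serre tree of $\Gamma_1$, and $C_{\Gamma_1}(b)=\langle b\rangle$. By (F2), $\Gamma_2$ is a restricted Γ-limit group.

Put $H_j=\langle a,b,h_j\rangle$ and s = qp, and let
$$L_j=\langle\Gamma,\ s,\ h_j^p\rangle\le\Gamma_2.$$
This is a restricted Γ-limit group generated by Γ and two further elements. It contains $a^p=a$ and $b^p=b^s$, so it contains $H_j^p$.

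Britton's lemma in $\Gamma_1$ gives $\langle\Gamma,H_j^p\rangle=\Gamma*_{\langle a\rangle}H_j^p$. Also $\Gamma_2=\langle\Gamma_1,s\mid b^s=b^p\rangle$, and this amalgam contains both associated subgroups ⟨b⟩ and $\langle b^p\rangle$. A second application of Britton's lemma gives
$$L_j=\bigl\langle\,\Gamma*_{\langle a\rangle}H_j^p,\ s\ \bigm|\ b^s=b^p\,\bigr\rangle.$$

The proper epimorphism $H_j\to H_{j-1}$ fixes a and b. It therefore extends to a proper epimorphism $L_j\to L_{j-1}$ fixing Γ and s. By (F1), dim Γ² ≥ k for every k. ∎

**Remark 6.2.** In any torsion-free hyperbolic group, chains of proper epimorphisms between two-generator subgroups have bounded length. By Delzant [D], these subgroups fall into finitely many isomorphism classes. No class can occur twice in a chain: iterating a proper self-epimorphism would give an infinite descending chain of algebraic sets, contrary to [S].

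## 7. Proof of Theorem C

Call an epimorphism L → L′ of restricted G-limit groups *admissible* if it fixes G pointwise and its kernel contains an element z with $C_L(z)=\langle z\rangle$. Admissible maps are proper.

Suppose that $L_0\to\cdots\to L_m=G$ is a chain of admissible maps, where $L_0$ is generated by G and n further elements. We construct such a chain of length 2m + 2 using n + 1 elements. Starting from n = m = 0, this gives length $2^{n+1}-2$, and (F1) finishes the proof.

For i < m, choose $z_i$ in the kernel of $L_i\to L_{i+1}$ with centralizer $\langle z_i\rangle$. Let $z_m$ generate a maximal cyclic subgroup of G. By (F2), the groups
$$M_i=L_i*\langle t\rangle,\qquad N_i=\langle L_i,t\mid[t,z_i]=1\rangle$$
are restricted G-limit groups.

Since $z_i$ dies in $L_{i+1}$, the map $M_i\to M_{i+1}$ factors through $N_i$. We obtain a chain of 2m + 2 epimorphisms
$$M_0\to N_0\to M_1\to N_1\to\cdots\to M_m\to N_m\to G,$$
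the last of which kills t. It remains to check that they are admissible.

Each source group is an HNN extension of $L_i$ with stable letter t. We claim that each kernel contains an element w that is hyperbolic in the Bass–Serre tree, and whose axis has trivial pointwise stabilizer.

- For the source $M_i$, take $w=[t,z_i]$. All edge stabilizers are trivial.
- For the source $N_i$, choose a conjugate $z'\notin\langle z_i\rangle$ of $z_i$ in $L_i$, and take w = [t,z′]. It lies in the kernel, since the map kills z′ or t. It is cyclically reduced. Up to a common conjugation, two adjacent edges of its axis have stabilizers $\langle z_i\rangle$ and $\langle z_i\rangle^{z'}$, and these intersect trivially by malnormality.

The centralizer of w acts faithfully by translations on the axis, so it is an infinite cyclic group ⟨z⟩. Then z also has centralizer ⟨z⟩. Finally, z lies in the kernel because the target is torsion-free. ∎

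## 8. The growth conjecture for linear groups

Let ξ(G) be the set of exponential growth rates e(G,X), as X ranges over the finite generating sets of G. For G non-elementary hyperbolic, Fujiwara and Sela proved that ξ(G) is well ordered, of type at least ω^ω. They proved equality assuming finite Krull dimension [FS, §§2, 4]. That assumption fails for Γ, but finite Cantor–Bendixson rank is enough.

**Proposition 8.1.** *If G is a linear, torsion-free, non-elementary hyperbolic group, for instance G = Γ, then ξ(G) has order type ω^ω.*

*Proof.* Fix c > 1. By [AL], there is an n such that every generating set X with e(G,X) ≤ c has at most n elements. Let 𝒳 be the closure, in the compact space of n-marked groups, of the set of generating n-tuples of G. Every point of 𝒳 has finite Cantor–Bendixson rank [OH1]. By compactness, the derived set $\mathcal X^{(m)}$ is empty for some finite m.

By [FS, §2], if generating tuples $X_i$ of G converge to a marked group (L,X), then $e(G,X_i)\to e(L,X)$. These tuples are dense in 𝒳, so e is continuous on 𝒳. By compactness again,
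$$e(\mathcal X)^{(m)}\subseteq e(\mathcal X^{(m)})=\varnothing.$$
So the well-ordered set ξ(G) ∩ [1,c], which is contained in e(𝒳), has type less than $\omega^m$. Since c was arbitrary, ξ(G) has type at most ω^ω. ∎
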